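# Non-abelian 3-manifold groups have irreducible representations of dimension two or three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a closed orientable 3-manifold is either abelian or has an irreducible complex representation of dimension 2 or 3. There is no hypothesis on homology, and the bound 3 is optimal. We also prove Przytycki's conjecture that the Kauffman bracket skein module of every nontrivial connected sum has torsion.

## 1. Introduction

All 3-manifolds are connected. Lens spaces include $S^3$ but not $S^1\times S^2$.

Is there a single matrix group that detects the non-commutativity of every 3-manifold group? Residual finiteness provides non-abelian representations, but it does not bound their dimension. Work on this question has concentrated on $\mathrm{SL}_2(\mathbb C)$, where the difficult case is that of toroidal rational homology spheres. A closed orientable 3-manifold $Y$ is known to have an irreducible $\mathrm{SL}_2(\mathbb C)$ representation in the following cases.

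* $H_1(Y)=0$ and $Y\ne S^3$. This is due to Zentner [Ze], building on Kronheimer and Mrowka [KM1]; see also [LPZ, BS1].
* $H_1(Y)$ is $(\mathbb Z/2)^r$ or $(\mathbb Z/3)^r$, and $Y$ is neither a lens space nor $\#^r\mathbb{RP}^3$. This is due to Ghosh, Sivek and Zentner [GSZ1].
* $H_1(Y)=\mathbb Z/4$ and $Y$ is not a lens space [GSZ2].

These results cannot extend to all homology groups. Motegi [Mo] found toroidal manifolds, one of them with $H_1=\mathbb Z/37$, whose $\mathrm{SL}_2(\mathbb C)$ representations are all abelian. To our knowledge, no bound on the dimension valid for all $Y$ was known. We find the optimal one.

**Theorem A.** *Let $Y$ be a closed orientable 3-manifold with non-abelian fundamental group; equivalently, $Y$ is not a lens space, $S^1\times S^2$ or $T^3$. Then $\pi_1Y$ has an irreducible complex representation of dimension 2 or 3.*

Both dimensions are needed. When $|H_1|$ is odd, every 2-dimensional representation can be twisted by a character into $\mathrm{SL}_2(\mathbb C)$, so Motegi's example requires dimension 3. The infinite dihedral group $\pi_1(\mathbb{RP}^3\#\mathbb{RP}^3)$ requires dimension 2.

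**Theorem B.** *The representation in Theorem A can be chosen unitary in each of the following cases.*

1. *$Y$ is a graph manifold (connected sums are allowed).*
2. *$Y$ is irreducible and $b_1(Y)>0$.*
3. *$Y$ is obtained from the exteriors of two nontrivial knots in $S^3$ by any gluing map, and all finite cyclic covers of $Y$ are rational homology spheres.*

Representations into one fixed algebraic group give small finite quotients. Assume the generalized Riemann hypothesis (GRH). Kuperberg [Ku, Theorem 3.4] showed that a finitely presented group with a non-abelian representation in $\mathrm{GL}_3(\mathbb C)$ then has one in $\mathrm{GL}_3(\mathbb F_p)$, with $\log p$ polynomially bounded in the length of the presentation. Orientability and homology can be computed in polynomial time, so we obtain the following.

**Corollary C.** *Assume GRH. If $Y$ is as in Theorem A and is triangulated with $t$ tetrahedra, then $\pi_1Y$ has a non-abelian finite quotient of order $\exp(t^{O(1)})$. In particular, lens space recognition is in* coNP.

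Lens space recognition is in NP by [LS], and small quotients of Seifert fibered groups were found in [HP]. See [BS2] for weaker hypotheses than GRH in arguments of this kind.

The main application in [GSZ1] was to Przytycki's conjecture [Ki, Problem 1.92(F)]. They proved it unless all summands but one are $\mathbb{RP}^3$. Of the remaining cases, $\mathbb{RP}^3\#\mathbb{RP}^3$ is due to Mroczkowski [Mr], and $L(p,1)\#^r\mathbb{RP}^3$ with $p$ even is due to Belletti and Detcherry [BD]. We prove the whole conjecture, by an argument independent of Theorem A.

**Theorem D.** *Let $M=M_1\#M_2$ be a compact oriented 3-manifold, where neither $M_i$ is $S^3$ with some (possibly no) balls removed. Then the Kauffman bracket skein module of $M$ over $\mathbb Z[A^{\pm1}]$ has torsion.*

### The idea of Theorem A

Let $Y=M_1\cup_TM_2$, where $T$ is a torus. Gauge theory gives curves of 2-dimensional representations of each side. In Motegi's examples, the curves of irreducible representations have no boundary value in common with the other side. We instead place the two representations in overlapping blocks:

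$$
\pi_1M_1\to\begin{pmatrix}*&*&0\\ *&*&0\\0&0&*\end{pmatrix},\qquad
\pi_1M_2\to\begin{pmatrix}*&0&0\\0&*&*\\0&*&*\end{pmatrix}.
$$

After twisting by characters, the matching condition on $T$ reduces to two equations. They ask for a path from left to right in a square to meet a path from bottom to top, *whatever the gluing map is*. This is carried out in §3, and the paths are constructed in §4. Sections 5 and 6 complete the proofs of Theorems A and B. Section 7 proves Theorem D.

We take the method of holonomy perturbations from [KM1, Ze, LPZ], and the use of Rong's theorem to find a minimal counterexample from [GSZ1].

## 2. Preliminaries

Call a representation *good* if it is irreducible of dimension 2 or 3. A *character* is a homomorphism to $\mathbb C^*$. Write $e(x)=e^{2\pi ix}$ and $D(x)=\operatorname{diag}(e(x),e(-x))$. The Dehn filling of $M$ along a slope $\gamma$ is $M(\gamma)$.

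### Results that we cite

We use geometrization freely. Let $W$ be a closed oriented 3-manifold, and let $w\subset W$ be a 1-cycle having odd intersection with some closed oriented surface. Then the instanton homology $I^w(W)$ is defined [Do]; we use complex coefficients. If it is nonzero, then $\pi_1W$ has an $\mathrm{SO}(3)$ representation whose class $w_2$ is dual to $w$.

**(F1)** [KM2, Theorem 7.21]. If $W$ is irreducible, then $I^w(W)\neq0$. More precisely, let $R$ be a connected surface that minimizes the Thurston norm in its class and has $w\cdot R$ odd. Then $2g(R)-2$ is an eigenvalue of the degree $-2$ operator $\mu(R)$ on $I^w(W)$.

**(F2)** [GSZ1, Proposition 9.5]. If $b_1(W)=1$ and $W$ contains no non-separating sphere, then $I^w(W)\ne0$.

For the next statement, let $W=M(\lambda)$, where $\mu,\lambda$ is a basis of $\pi_1\partial M$, and let $w$ be a knot in the interior of $M$. A *twisted representation* is a homomorphism $\rho:\pi_1(M\setminus w)\to \mathrm{SU}(2)$ that sends the meridian of $w$ to $-1$. A point $(\alpha,\beta)$ of $\mathbb T=(\mathbb R/\mathbb Z)^2$ is a *boundary value* of $\rho$ if, after conjugation, $\rho(\mu)=D(\alpha)$ and $\rho(\lambda)=D(\beta)$. Put $c_0=\{\beta=0\}$.

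**(F3)** [Ze, LPZ]. Let $\psi_u$, $0\le u\le1$, be a smooth isotopy of $\mathbb T$ from the identity, through area-preserving maps that commute with $-1$. Suppose that no $\psi_u(c_0)$ contains a boundary value of an abelian twisted representation, and that $\psi_1(c_0)$ contains no boundary value at all. Then $I^w(W)=0$.

To explain this formulation, [Ze, Theorem 4.2] realizes maps $\psi'_u$, uniformly as close to $\psi_u$ as we like, by a path of holonomy perturbations in a collar of $\partial M$. The perturbed critical points are the twisted representations with a boundary value on $\psi'_u(c_0)$. By compactness, none is reducible for any $u$, and there are none for $u=1$. Invariance of instanton homology under such perturbations [LPZ, §4] gives $I^w(W)=0$. These papers apply the argument to knots in homology spheres, but the perturbation uses only the collar, over which the bundle is trivial.

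We also use three topological results.

**(T1)** [Ga], [HL, Corollary 1.2]. If 0-surgery on a null-homotopic knot in a lens space contains a non-separating sphere, then the knot bounds a disk.

**(T2)** [Ro, Theorem 3.9]. In an infinite sequence $Y_1\to Y_2\to\cdots$ of degree-one maps of closed oriented 3-manifolds, all but finitely many maps are homotopy equivalences.

**(T3)** The orbifold theorem [BP, CHK] and Dunbar's classification [Du]. Let $J\subset S^3$ be a hyperbolic knot and $n\geq3$. The orbifold with underlying space $S^3$ and cone angle $2\pi/n$ along $J$ is hyperbolic, unless $J$ is the figure-eight knot and $n=3$.

### Elementary constructions

For a homomorphism $x:G\to\mathbb Z/2$, let $\mathbb R_x$ be $\mathbb R$ with $g$ acting by $(-1)^{x(g)}$. Put $\Omega=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

**Lemma 2.1.**

(a) *A free product of two nontrivial finitely generated abelian groups has an irreducible $\mathrm U(2)$ representation.*

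(b) *If $a,b\ge2$ and $|c|\neq1$, then $\langle x,y\mid x^a,y^b,(xy)^c\rangle$ has an irreducible $\mathrm{PU}(2)$ representation.*

(c) *If $z:G\to\mathbb R_x$ is a cocycle, then $g\mapsto D(uz(g))\,\Omega^{x(g)}$ is a $\mathrm U(2)$ representation for every $u\in\mathbb R$. If $x\neq0$ and $[z]\ne0$, it is irreducible for some $u$.*

*Proof.* (a) Represent each factor by the sum of the trivial character and a nontrivial unitary character. Use two orthonormal bases with no line in common.

(b) We may assume $c\geq2$. Put $\theta_m=\pi\lfloor m/2\rfloor/m\in[\pi/3,\pi/2]$. Take elements of $\mathrm{SU}(2)$ with eigenvalue angles $\theta_a$ and $\theta_b$, and vary the angle between their axes in $(0,\pi)$. They never commute. The angle of their product takes every value strictly between $|\theta_a-\theta_b|\le\pi/6$ and $\theta_a+\theta_b\ge2\pi/3$, and in particular the value $\theta_c$.

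(c) The cocycle identity shows that this is a homomorphism. If $x\ne0$ and $[z]\neq0$, then $z$ is nonzero on $\ker x$, so the image is non-abelian for generic $u$. ∎

Through the end of §5 we use the following notation. The manifold $Y=M_1\cup_TM_2$ is an oriented rational homology sphere, split along a torus $T$. By duality and the Mayer–Vietoris sequence, $b_1(M_i)=1$ and $H_2(M_i;\mathbb Z)=0$. The kernel of $H_1(T)\to H_1(M_i)$ is generated by
$$\kappa_i=n_i\lambda_i,$$
where $\lambda_i$ is primitive and $n_i\ge1$. The classes $\kappa_1,\kappa_2$ are linearly independent.

Since $\mathbb C^*$ and $\mathrm U(1)$ are divisible, the following hold both for characters and for unitary characters.

* A character of $\pi_1T$ extends over $\pi_1M_i$ if and only if it kills $\kappa_i$.
* A character of $\pi_1M_1$ can take any prescribed value on $\kappa_2$.

Here and below, the roles of $M_1$ and $M_2$ can be exchanged.

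Every projective representation of $\pi_1M_i$ or $\pi_1Y$ lifts to a linear one, because the obstruction lies in $\operatorname{Hom}(H_2,\mathbb C^*)=0$. In the same way, projective unitary representations have unitary lifts.

**Lemma 2.2.** *If $\pi_1M_1$ has an irreducible representation in $\mathrm{PGL}_k(\mathbb C)$ that kills $\kappa_2$, then $\pi_1Y$ has an irreducible representation in $\mathrm{GL}_k(\mathbb C)$. The same holds for $\mathrm{PU}(k)$ and $\mathrm U(k)$.*

*Proof.* Choose a lift $\rho$ and twist it by a character so that $\rho(\kappa_2)=1$. The group $\rho(\pi_1T)$ lies in a connected abelian Lie group $B$. In the unitary case take a maximal torus. In general take the units of the commutative algebra spanned by $\rho(\pi_1T)$; they form the complement of a hypersurface in a complex vector space, so they are connected.

Now $\rho|_{\pi_1T}$ factors through the image of $H_1(T)$ in $H_1(M_2)$. As $B$ is divisible, it extends to a homomorphism $H_1(M_2)\to B$. Glue this to $\rho$ by van Kampen's theorem. ∎

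In particular, if $\pi_1Y$ has no irreducible $\mathrm U(2)$ representation, then:

**(†)** *For $\{i,j\}=\{1,2\}$, every $\mathrm U(2)$ representation of $\pi_1M_i$ that sends $\kappa_j$ to a scalar has abelian image.*

**Lemma 2.3.** *Suppose $\pi_1Y$ has no irreducible $\mathrm U(2)$ representation. Let $X,X'\subset Y$ be submanifolds, each bounded by one torus, that are disjoint or are the two sides of a torus. Then for one of them, say $X$, we have $H_1(X)\cong\mathbb Z$, and $H_1(\partial X)\to H_1(X)$ is onto.*

*Proof.* Collapse the complement of their interiors, which is connected, to a point. This gives a surjection from $\pi_1Y$ onto $H_1(X,\partial X)*H_1(X',\partial X')$. By Lemma 2.1(a), one factor is trivial, say the first. Then $H^2(X)=0$ by duality, so $H_1(X)$ is torsion-free. ∎

## 3. Gluing in dimension three

**Definition 3.1.** A *crossing* for $M_i$ is a continuous path $(\chi_u,\chi'_u)$, $0\le u\le1$, of pairs of unitary characters of $\pi_1T$ such that:

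1. each $\chi_u\oplus\chi'_u$ extends to a representation $\pi_1M_i\to\mathrm U(2)$;
2. $\chi_u(\kappa_i)=e(s(u))$, where $s$ is continuous, $s(0)=0$, $s(1)=1$, and $0<s(u)<1$ for $0<u<1$.

The extensions need not depend continuously on $u$. For $0<u<1$ they are irreducible, because abelian representations kill $\kappa_i$.

We need a version of the standard obstruction to deforming an abelian representation; compare [Kl].

**Lemma 3.2.** *Let $G$ be a finitely generated group whose abelianization is infinite cyclic, generated by $m\in G$. Suppose that non-abelian representations $\tau_k:G\to\mathrm U(2)$ converge to an abelian representation $\tau$, and that $\tau(m)^N$ is scalar, where $N\geq 1$. Then the kernel of $G\to\mathbb Z/N$ has $b_1\ge2$.*

*Proof.* Choose generators $m,g_1,\dots,g_r$ with each $g_j$ in $G'=[G,G]$. Then $G'$ is generated by the conjugates of the $g_j$ by powers of $m$. The numbers $\varepsilon_k=\max_j\|\tau_k(g_j)-1\|$ are positive and tend to zero. After passing to a subsequence, the limit
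$$z(g)=\lim_k\frac{\tau_k(g)-1}{\varepsilon_k}$$
exists for each $g=g_j$, and is nonzero for some $j$.

Since $\tau$ is trivial on $G'$, the limit then exists for all $g\in G'$, and satisfies
$$z(gh)=z(g)+z(h),\qquad z(mgm^{-1})=\tau(m)z(g)\tau(m)^{-1}.$$
Thus $z$ is invariant under conjugation by $m^N$. It extends to a homomorphism from $G'\rtimes\langle m^N\rangle$ to a real vector space, nonzero on $G'$. Together with the projection to $\langle m^N\rangle$, this gives $b_1\ge2$. ∎

**Proposition 3.3.** *Suppose that $M_1$ and $M_2$ have crossings and that $H_1(M_2)\cong\mathbb Z$. Let $N\geq1$ be the absolute value of $[\kappa_1]\in H_1(M_2)$, and suppose that the $N$-fold cyclic cover of $M_2$ has $b_1=1$. Then $\pi_1Y$ has a good unitary representation.*

*Proof.* We may assume that there is no irreducible $\mathrm U(2)$ representation, so (†) holds.

*Two paths in a square.* Let $(\chi_u,\chi'_u)$ and $(\xi_v,\xi'_v)$ be crossings for $M_1$ and $M_2$. Define paths $\gamma_i=(s_i,t_i)$ in $\mathbb R^2$ by
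$$
e(s_1)=\chi_u(\kappa_1),\quad e(t_1)=\frac{\chi_u(\kappa_2)}{\chi'_u(\kappa_2)},
\qquad
e(s_2)=\frac{\xi_v(\kappa_1)}{\xi'_v(\kappa_1)},\quad e(t_2)=\xi_v(\kappa_2).
$$
By (†), the two ratios differ from 1 when $0<u,v<1$. We can therefore choose the lifts so that both paths lie in $[0,1]^2$ and meet its boundary only at their endpoints. The path $\gamma_1$ joins the left side to the right side, and $\gamma_2$ joins the bottom to the top. So they intersect.

No endpoint of $\gamma_2$ is a corner. Otherwise, let $v$ tend to that endpoint. By compactness, a sequence of irreducible extensions of $\xi_v\oplus\xi'_v$ converges to a representation of $\pi_1M_2$ that sends $\kappa_1$ to a scalar. The limit is abelian by (†). Lemma 3.2 then contradicts the hypothesis on the cyclic cover.

Hence $\gamma_2$ misses the left and right sides, and the intersection lies in the open square. It gives irreducible unitary representations $\sigma$ of $\pi_1M_1$ and $\tau$ of $\pi_1M_2$, with $\sigma|_T=\chi'\oplus\chi$ and $\tau|_T=\xi\oplus\xi'$, such that
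$$
\chi(\kappa_1)=\frac{\xi(\kappa_1)}{\xi'(\kappa_1)},\qquad
\xi(\kappa_2)=\frac{\chi(\kappa_2)}{\chi'(\kappa_2)}. \tag{1}
$$

*Matching the boundary characters.* The equations (1) are preserved when we twist $\sigma$ or $\tau$ by a unitary character of its own side. Twist so that
$$\chi'(\kappa_2)=1,\qquad \xi'(\kappa_1)=1. \tag{2}$$
By (1), the character $\chi/\xi$ now kills both $\kappa_1$ and $\kappa_2$. Extend it over $\pi_1M_2$, and twist $\tau$ by the extension. This preserves (2) and makes $\xi=\chi$.

By (2), $\chi'$ extends to a unitary character of $\pi_1M_2$, and $\xi'$ extends to one of $\pi_1M_1$. The representations
$$\sigma\oplus\xi':\pi_1M_1\to\mathrm U(2)\times\mathrm U(1),\qquad
\chi'\oplus\tau:\pi_1M_2\to\mathrm U(1)\times\mathrm U(2)$$
both restrict to $\chi'\oplus\chi\oplus\xi'$ on $T$. They therefore define a representation $\pi_1Y\to\mathrm U(3)$.

The nonzero proper invariant subspaces for $\pi_1M_1$ are $\langle e_1,e_2\rangle$ and $\langle e_3\rangle$. Those for $\pi_1M_2$ are $\langle e_1\rangle$ and $\langle e_2,e_3\rangle$. None is common to both, so the representation is irreducible. ∎

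## 4. Existence of crossings

In this section write $M,\lambda,n,\kappa$ for $M_1,\lambda_1,n_1,\kappa_1$, and complete $\lambda$ to a basis $\mu,\lambda$ of $H_1(T)$. Let $\Sigma$ be an oriented surface generating $H_2(M,T)\cong\mathbb Z$, so that $[\partial\Sigma]=\pm\kappa$. Intersection with $\Sigma$ defines a surjection $\phi:\pi_1M\to\mathbb Z$ with $\phi(\lambda)=0$ and $\phi(\mu)=\pm n$.

**Proposition 4.1.** *Suppose that (†) holds and that $M(\lambda)$ contains no non-separating sphere. Then $M$ has a crossing.*

*Proof.* Choose a knot $w$ in the interior of $M$ with $\phi(w)=1$. Then $I^w(M(\lambda))\ne0$ by (F2).

*Step 1: reduction to a path in an annulus.* Let $m$ be the meridian of $w$. It has infinite order in $H_1(M\setminus w)$, because $H_2(M)=0$. Puncturing $\Sigma$ shows that $\kappa=\pm m$ in that group. So there is a unitary character $\epsilon$ of $\pi_1(M\setminus w)$ with $\epsilon(m)=\epsilon(\kappa)=-1$.

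If $\rho$ is a twisted representation, then $\epsilon\rho$ is a $\mathrm U(2)$ representation of $\pi_1M$. If $\rho$ has boundary value $(\alpha,\beta)$, then the restriction of $\epsilon\rho$ to $T$ is a sum $\chi\oplus\chi'$ depending continuously on $(\alpha,\beta)$, and
$$\chi(\kappa)=e\big(n\beta+\tfrac12\big). \tag{3}$$

Let
$$C=(\mathbb R/\mathbb Z)\times\big[-\tfrac1{2n},\tfrac1{2n}\big],$$
and let $\Lambda\subset C$ be the set of points that represent boundary values. Regard the interior $C^\circ$ as a subset of $\mathbb T$. By (3), a twisted representation with a boundary value in $C^\circ$ is non-abelian.

It suffices to find a path in $\Lambda$ joining the two components of $\partial C$. Such a path has a subpath that joins them and has interior in $C^\circ$, and by (3) this is a crossing. Suppose that there is no such path.

*Step 2: an invariant circle that misses $\Lambda$.* The set $\Lambda$ is compact, and is semialgebraic in the matrix entries. So it has finitely many components, and they are path-connected. Thus $\Lambda\cup\partial C$ is a union of two disjoint compact sets, each containing one boundary circle. Take a smooth function equal to $-1$ on one set and $1$ on the other. An intermediate regular level set contains an essential circle $c\subset C^\circ\setminus\Lambda$.

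Write $\kappa_2=a\mu+b\lambda$, where $a\ne0$. Consider the open segments
$$\{(-b\beta/a,\ \beta)\},\qquad\{(\tfrac12-b\beta/a,\ \beta)\},\qquad |\beta|<\tfrac1{2n}.$$
A twisted representation with a boundary value on either segment would be non-abelian and would send $\kappa_2$ to $\pm1$. By (†), applied to $\epsilon\rho$, both segments miss $\Lambda$. Both meet $c$. Therefore $P=(0,0)$ and $Q=(\frac12,0)$ lie in the same component of $C^\circ\setminus\Lambda$.

The set $\Lambda$ is invariant under $-1$, and $C^\circ/\pm1$ is an open disk with two branch points $P,Q$. So there is a smooth embedded arc from $P$ to $Q$ in this disk, radial near its ends, that misses the image of $\Lambda$. Any two such arcs in a disk are isotopic through arcs with the same endpoints that are radial near their ends. Taking preimages gives a smooth family of $(-1)$-invariant embedded circles $c_u\subset C^\circ$, with $c_0=\{\beta=0\}$ and $c_1\cap\Lambda=\varnothing$.

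*Step 3: making the isotopy area-preserving.* Contract the area form with the velocity of the family to get a 1-form on each $c_u$. This form is invariant under $-1$, which reverses the orientation of $c_u$. So its integral is zero, and it is exact. Choose primitives depending smoothly on $u$, extend them over $\mathbb T$, and average over $\pm1$. The resulting Hamiltonian isotopy $\psi_u$ commutes with $-1$ and satisfies $\psi_u(c_0)=c_u$.

Now (F3) gives $I^w(M(\lambda))=0$, a contradiction. ∎

The next two lemmas deal with non-separating spheres.

**Lemma 4.2.** *Suppose that $n=1$, that $T$ is incompressible in $M$, and that $M(\lambda_2)$ is a lens space. Then $M(\lambda)$ contains no non-separating sphere.*

*Proof.* Let $d=|\phi(\lambda_2)|\geq1$, and let $\widetilde M$ be the cover determined by $\phi$ modulo $d$. Its boundary is one torus, whose homology has basis $\lambda,\lambda_2$. The cover extends to unbranched covers of both fillings $M(\lambda)$ and $M(\lambda_2)$. In particular, $\widetilde M(\lambda_2)$ is a lens space.

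The core of this last filling is isotopic to $\lambda$, which is null-homologous in $\widetilde M$ because $\Sigma$ lifts. So the core is null-homologous in the lens space, hence null-homotopic, and its 0-surgery is $\widetilde M(\lambda)$. It does not bound a disk, since $\partial\widetilde M$ is incompressible. By (T1), $\widetilde M(\lambda)$ contains no non-separating sphere. A non-separating sphere in $M(\lambda)$ would lift to one. ∎

**Lemma 4.3.** *If $n$ is even and $M(\lambda)$ contains a non-separating sphere, then $M$ has a crossing.*

*Proof.* Let $x$ be $\phi$ modulo 2. Since $n$ is even, $x$ vanishes on $\pi_1T$. By Poincaré–Lefschetz duality, the image of
$$H^1(M;\mathbb R_x)\to H^1(T;\mathbb R)=\mathbb R^2$$
has dimension one. Choose a cocycle $z$ that is nonzero on $\pi_1T$. It defines an action $g\cdot r=(-1)^{x(g)}r+z(g)$ of $\pi_1M$ on $\mathbb R$, in which some element is a nontrivial translation.

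We claim that $z(\lambda)\ne0$. Otherwise the action descends to $\pi_1M(\lambda)$. We have $M(\lambda)=(S^1\times S^2)\#Z$ with $b_1(Z)=0$. The homomorphism $\phi$ vanishes on $\pi_1Z$, so this group acts by translations, and hence trivially. The generator of $\pi_1(S^1\times S^2)$ has $\phi=\pm1$ and acts by a reflection. So the image of the action has order two, a contradiction.

Scale $z$ so that $z(\kappa)=1$. The representations of Lemma 2.1(c) restrict on $T$ to $e(uz)\oplus e(-uz)$. For $0\le u\le1$ these form a crossing. ∎

*Remark.* For $n=2$, Proposition 4.1 and Lemma 4.3 take the place of the pinch map onto the twisted $I$-bundle over the Klein bottle in [GSZ1, Proposition 4.5], which we do not use. That map requires an additional hypothesis. The rational longitude of a knot of order two in $L(8,1)$ has order two and is divisible by two in the homology of the exterior, whereas that of the $I$-bundle is not divisible by two.

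## 5. Rational homology spheres

**Theorem 5.1.** *Every rational homology sphere with non-abelian fundamental group has a good representation. If it is a graph manifold, the representation can be chosen unitary.*

*Proof.* Suppose that the first statement fails, and consider the counterexamples with the least $|H_1|$. Degree-one maps are surjective on fundamental groups. So the target of a degree-one map from such a counterexample is another one, unless its fundamental group is abelian. By (T2), we can choose $Y$ among them with the following property.

**(M)** *If $Y\to Y'$ has degree one and is not injective on fundamental groups, then $\pi_1Y'$ is abelian.*

**Step 1: $Y$ is irreducible and toroidal.** If $Y$ were a nontrivial connected sum, both summands would have nontrivial abelian fundamental group by (M). This contradicts Lemma 2.1(a). So $Y$ is irreducible.

If $Y$ contains no incompressible torus, then it is hyperbolic or is Seifert fibered over $S^2$ with three singular fibers. The holonomy, or Lemma 2.1(b), gives an irreducible projective representation of dimension 2. Its lift is good, a contradiction.

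**Step 2: choice of the torus.** Take a maximal family of disjoint, pairwise non-parallel incompressible tori. They all separate, so the dual graph is a tree with at least two leaves. In a piece corresponding to a leaf, every incompressible torus is boundary-parallel. Such a piece is hyperbolic, or is Seifert fibered over the disk with two singular fibers.

Apply Lemma 2.3 to two leaves. We obtain a leaf piece $M_2$ with $H_1(M_2)\cong\mathbb Z$, generated by the image of $H_1(T)$, where $T=\partial M_2$. Let $M_1$ be the other side of $T$. Then $n_2=1$. Put $n=n_1$, and let $d\geq1$ be the absolute value of $[\lambda_1]\in H_1(M_2)$. The integer $N$ of Proposition 3.3 is $nd$.

**Step 3: $M_1(\lambda_2)$ and $M_2(\lambda_1)$ are lens spaces.** Both are rational homology spheres, so it suffices to show that their fundamental groups are abelian.

Since $\lambda_2$ is null-homologous in $M_2$, we can pinch $M_2$ onto a solid torus; see [GSZ1, Proposition 4.2] for this classical construction. We obtain a degree-one map $Y\to M_1(\lambda_2)$. It kills the nontrivial element $\lambda_2$ of $\pi_1Y$, so (M) applies. If $n=1$, the same argument works for $M_2(\lambda_1)$.

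Suppose $n\geq2$. By Lemma 2.2, $M_2(\lambda_1)$ has no good representation. The $nd$ characters of $\pi_1M_2$ that kill $\kappa_1$ all extend over $\pi_1Y$. Hence
$$|H_1(M_2(\lambda_1))|=d<nd\le|H_1(Y)|.$$
By the minimality of $|H_1(Y)|$, the group $\pi_1M_2(\lambda_1)$ is abelian. This proves the claim.

Let $E$ be the $d$-fold cyclic cover of $M_2$. It is the preimage of $M_2$ in the universal cover $S^3$ of $M_2(\lambda_1)$, and its boundary is connected. So $E$ is the exterior of a knot $J\subset S^3$ whose meridian is a lift of $\lambda_1$.

**Step 4: the case $n\le2$.** Lemma 4.2 and Proposition 4.1 give a crossing for $M_2$. They also give one for $M_1$ if $n=1$. If $n=2$, then either Proposition 4.1 or Lemma 4.3 gives a crossing for $M_1$.

The $N$-fold cyclic cover of $M_2$ is $E$ or the double cover of $E$. Both have $b_1=1$; for the double cover, this holds because the determinant of $J$ is odd. Proposition 3.3 gives a good representation, a contradiction.

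**Step 5: the case $n\ge3$.** By Lemma 2.2, it suffices to find an irreducible projective representation of dimension 2 or 3 of
$$\Pi=\pi_1M_2/\langle\!\langle\kappa_1\rangle\!\rangle.$$

Suppose $M_2$ is Seifert fibered. The quotient of $\pi_1M_2$ by the regular fiber is $\langle x,y\mid x^a,y^b\rangle$ with $a,b\geq2$, and $\pi_1T$ maps onto $\langle xy\rangle$. Thus $\kappa_1$ maps to $(xy)^c$ with $n\mid c$. Lemma 2.1(b) applies.

Suppose $M_2$ is hyperbolic, so that $J$ is hyperbolic. The group $\Pi$ is the fundamental group of the orbifold with underlying space $M_2(\lambda_1)$ and cone angle $2\pi/n$ along the core. This orbifold is regularly covered by the orbifold $O$ of (T3), with singular set $J$.

If $O$ is hyperbolic, then the normal subgroup $\pi_1O$ of $\Pi$ is a cocompact lattice in $\mathrm{PGL}_2(\mathbb C)$. By Mostow rigidity, conjugation by each element of $\Pi$ is induced by a unique isometry of $\mathbb H^3$. These isometries preserve orientation, since the deck transformations of $O$ do. We get a representation $\Pi\to\mathrm{PGL}_2(\mathbb C)$ whose image contains a lattice. It is therefore irreducible.

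Otherwise $J$ is the figure-eight knot and $n=3$. The figure-eight knot complement has the least volume among orientable cusped hyperbolic 3-manifolds [CM], so $d=1$ and $M_2=E$. Its Alexander module $\mathbb Z[t^{\pm1}]/(t^2-3t+1)$ reduces modulo 2 to $\mathbb F_4$. Hence $\pi_1E$ surjects onto $\mathbb F_4\rtimes\mathbb F_4^*\cong A_4$, with the meridian going to an element of order three. This surjection kills $\kappa_1=3\lambda_1$, and $A_4$ has an irreducible representation of dimension 3.

Every case gives a contradiction, which proves the first statement.

For the second statement, run the same argument among graph manifolds, with unitary representations throughout. The connected summands of a graph manifold, and the fillings in Step 3, are again graph manifolds. The hyperbolic cases do not occur, and all the other representations constructed above are unitary. ∎

**Proof of Theorem B(3).** Write $Y=M_1\cup_TM_2$, where the $M_i$ are the knot exteriors. We may assume (†). By (T1) and Proposition 4.1, both sides have crossings.

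Suppose that the $N$-fold cyclic cover of $M_2$ has $b_1>1$. Then $H^1(M_2;\mathbb C_\psi)\ne0$ for some nontrivial character $\psi$ with $\psi(\kappa_1)=1$. Extend $\psi$ over $\pi_1Y$. It is nontrivial on $\pi_1T$, so $H^*(T;\mathbb C_\psi)=0$. The Mayer–Vietoris sequence gives $H^1(Y;\mathbb C_\psi)\ne0$. The finite cyclic cover of $Y$ determined by $\psi$ then has $b_1>0$, contrary to the hypothesis.

So Proposition 3.3 applies. ∎

## 6. Positive first Betti number

**Theorem 6.1.** *Let $Y$ be closed, oriented and irreducible, with $b_1(Y)>0$. If $\pi_1Y$ has no good unitary representation, then $Y=T^3$.*

*Proof.* Put $V=H^1(Y;\mathbb F_2)$, and let $F\subset V$ consist of the reductions of integral classes. Then $\dim F=b_1(Y)$.

**Step 1: $\mathrm{SO}(3)$ representations.** Every $\mathrm{SO}(3)$ representation has abelian image, since otherwise its complexification would have a good summand. If the image lies in a circle, then $w_2$ is the reduction of a torsion class and vanishes on oriented surfaces. Otherwise the image is a Klein four-group, and the representation is
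$$\mathbb R_x\oplus\mathbb R_y\oplus\mathbb R_{x+y},\qquad w_2=x^2+xy+y^2, \tag{4}$$
with $x,y\in V$ independent. By (F1), representations of the second kind exist. So $\dim V\geq2$.

**Step 2: $V=F$, and its dimension is three.** For independent $x,y\in V$, the representation (4) in $\mathrm{SO}(3)=\mathrm{PU}(2)$ cannot lift to $\mathrm U(2)$, because a lift would be irreducible. So its class $w_2$ is nonzero on some integral homology class. Squares of elements of $V$ vanish on integral classes. By Poincaré duality, it follows that
$$\text{for all independent }x,y\in V\text{ there is }z\in F\text{ with }xyz\ne0. \tag{5}$$

Fix a nonzero $x\in F$, so that $x^2=0$. By (5), the pairing $(y,z)\mapsto xyz$ embeds $V/\langle x\rangle$ in the dual of $F/\langle x\rangle$. Hence $V=F$, and the triple product is alternating.

We now use a Pfaffian argument, as in [DS]. For each nonzero $x\in V$, the alternating form $\omega_x(y,z)=xyz$ has radical $\langle x\rangle$. So $\dim V=2k+1$ with $k\geq1$. In a basis of $V$, let $p(x)$ be the vector of principal $2k\times2k$ Pfaffians of $\omega_x$. Its entries are homogeneous polynomials of degree $k$. It lies in the radical of $\omega_x$, and it is nonzero exactly when $\omega_x$ has rank $2k$.

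Thus $p(x)$ is proportional to $x$, even over $\overline{\mathbb F}_2$. The polynomial identities $x_ip_j=x_jp_i$ give $p(x)=f(x)x$, where $f$ is homogeneous of degree $k-1$ and has no nonzero root in $V$. The Chevalley–Warning theorem forces $k=1$.

**Step 3: the Thurston norm vanishes.** The cup product $\Lambda^2V\to H^2(Y;\mathbb F_2)$ is now an isomorphism. By (4), each nonzero class is $w_2$ of exactly one conjugacy class of $\mathrm{SO}(3)$ representations. The corresponding flat connection is nondegenerate, because $H^1(Y;\mathbb R_x)=0$ for $x\neq0$ by Lemma 2.1(c).

For each admissible $w$, the generators of $I^w(Y)$ are therefore all related by $\mathrm{SO}(3)$ gauge transformations. These change the grading by multiples of 4. (The change is $\pm2p_1$ of a bundle on the spin manifold $S^1\times Y$, and this $p_1$ is even.) So every operator $\mu(R)$ is zero, for degree reasons.

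By (F1), every connected non-separating norm-minimizing surface is a torus. Hence $H_2(Y)$ is generated by non-separating tori, which are incompressible because $Y$ is irreducible. By (5), some three of them have nonzero triple intersection number.

**Step 4: $Y=T^3$.** Isotope these three tori off the JSJ tori. No two of the three can be made disjoint. So they lie in one piece, and none is parallel to its boundary. That piece is therefore Seifert fibered, and each torus is isotopic to a vertical or a horizontal one.

Three vertical tori in general position have no common point, so one of the tori is horizontal. Then the piece is closed and finitely covered by $T^3$. Thus $\pi_1Y$ is torsion-free and virtually $\mathbb Z^3$, and it surjects onto $\mathbb Z^3$. It follows that $\pi_1Y=\mathbb Z^3$ and $Y=T^3$. ∎

**Proof of Theorems A and B.** Suppose $Y$ is a nontrivial connected sum. Then $\pi_1Y$ surjects onto the non-abelian fundamental group of a prime summand, or onto a free product as in Lemma 2.1(a). So we may assume that $Y$ is prime, and hence irreducible. Theorems 5.1 and 6.1 now give Theorem A and parts (1) and (2) of Theorem B. Part (3) was proved in §5. ∎

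## 7. Torsion in skein modules

The skein module $\mathcal S(M)$ is spanned over $\mathbb Z[A^{\pm1}]$ by isotopy classes of framed links, subject to
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-A^2-A^{-2})L.$$

Przytycki [Pr] detects torsion at $A=-1$ by bending $\mathrm{SL}_2$ representations along the separating sphere. This fails for an $\mathbb{RP}^3$ summand, whose representations are central. Following [BD], we work at a fourth root of unity, where skein modules have been related to $\mathrm{SL}_2$ characters in [Si, FKL]. The new step is to use $\mathrm{PSL}_2$ representations that do not lift.

**Proof of Theorem D.** Filling boundary spheres with balls does not change the skein module, so assume there are none. By [Mr], we may assume $M_1\ne\mathbb{RP}^3$.

**Step 1: representations.** We choose links $w_i\subset M_i$ and representations
$$\rho_i:\pi_1(M_i\setminus w_i)\to\mathrm{SL}_2(\mathbb C)$$
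that send the meridians of $w_i$ to $-1$. We require that the projective image of $\rho_2$ be nontrivial, and that the projective image of $\rho_1$ have more than two elements.

If $H_1(M_i)$ is infinite, take $w_i$ empty and $\rho_i$ with infinite cyclic image. Otherwise $M_i$ is closed, and we first choose a $\mathrm{PSL}_2(\mathbb C)$ representation as follows.

* If $|H_1(M_i)|>2$, map onto a cyclic group of order greater than two or onto a Klein four-group.
* If $|H_1(M_i)|\le2$ and $M_i\neq\mathbb{RP}^3$, take an irreducible representation. One exists by [Ze] and by the case $H_1=\mathbb Z/2$ of [GSZ1, Theorem 1.2].
* If $M_i=\mathbb{RP}^3$, take the nontrivial representation.

Let $w_i$ be a link dual to the class $w_2$ of this representation. On the complement of $w_i$ there is a lift $\rho_i$ of the required kind.

Put $w=w_1\cup w_2$, disjoint from the connected-sum sphere $S$, and give it any framing. For $g\in\mathrm{SL}_2(\mathbb C)$, let $\rho_g=\rho_1*g\rho_2g^{-1}$. For a link $L\subset M\setminus w$ with components $L_j$, put
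$$F_g(L)=\prod_j\big(-\operatorname{tr}\rho_g(L_j)\big).$$
The trace identities [Bu] give
$$F_g(L_\times)=-F_g(L_0)-F_g(L_\infty),\qquad F_g(L\sqcup\bigcirc)=-2F_g(L). \tag{6}$$

**Step 2: an auxiliary invariant.** Cap off $\partial M$ with handlebodies. Let $\Theta(L)$ be the Witten–Reshetikhin–Turaev invariant of a framed link $L$ in the resulting closed manifold, at $\zeta=e^{\pi i/6}$ [Li, Chapter 13]. Up to a nonzero constant, it is the Kauffman bracket at $\zeta$ of $L$ together with a surgery link, each component of which carries the color $\varnothing-(\text{core})$.

At $\zeta$, a trivial loop has value $-1$. Changing one smoothing in a planar state changes the number of loops by one, so $\Theta(L_\infty)=-\Theta(L_0)$. Since $\zeta-\zeta^{-1}=i$, we obtain
$$\Theta(L_\times)=i\,\Theta(L_0)=-i\,\Theta(L_\infty),\qquad\Theta(L\sqcup\bigcirc)=-\Theta(L). \tag{7}$$

In particular, a crossing change reverses the sign of $\Theta$. Band moves, framing changes and the addition of trivial loops multiply $\Theta$ by nonzero constants. So whether $\Theta(L)$ vanishes depends only on $[L]\in H_1(M;\mathbb F_2)$.

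Moreover, $\Theta$ is not identically zero. Adding a 0-framed meridian to every component of the surgery link presents $S^3$. The invariant of $S^3$ is nonzero, and it is a linear combination of the values of $\Theta$ on sublinks of these meridians. Those links can be isotoped off the handlebodies into $M$.

**Step 3: functionals on the skein module.** Define
$$\Phi_g(L)=\Theta(L\cup w)\,F_g(L).$$
When a strand of $L$ passes through $w$, both factors change sign. So $\Phi_g$ is an isotopy invariant of framed links in $M$. By (6) and (7),
$$\Phi_g(L_\times)=-i\,\Phi_g(L_0)+i\,\Phi_g(L_\infty),\qquad \Phi_g(L\sqcup\bigcirc)=2\Phi_g(L).$$
Thus $\Phi_g$ defines a module map $\mathcal S(M)\to\mathbb C$, with $A$ acting as $-i$. If $L$ is disjoint from $S$, then $\Phi_g(L)$ does not depend on $g$.

**Step 4: $\Phi_g(L)$ depends on $g$ for some $L$.** Suppose that $\rho_1(x_1)$ and $\rho_2(x_2)$ are non-central. Then $\operatorname{tr}\rho_g(x_1x_2)$ is a non-constant function of $g$, because the conjugates of a nonzero traceless matrix affinely span $\mathfrak{sl}_2$.

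Call a loop in $M\setminus w$ *visible* if its trace under $\rho_g$ is not identically zero in $g$. We claim that visible loops span $H_1(M;\mathbb F_2)$. Suppose that $\delta\in H^1(M;\mathbb F_2)$ vanishes on them. Then $\delta$ vanishes on all elements of either free factor that have central image. By the preceding paragraph, it takes a single value $c$ on all elements of either factor that have non-central image. The projective image of $\rho_1$ has more than two elements, so there are $x,x'$ in the first factor such that $x$, $x'$ and $xx'$ all have non-central image. Hence $c=2c=0$, and $\delta=0$. This proves the claim.

By Step 2, there is now a link $L$ with visible components and $\Theta(L\cup w)\ne0$. Since $\mathrm{SL}_2(\mathbb C)$ is an irreducible variety, $\Phi_g(L)$ is not identically zero. Obtain $L'$ by adding two copies of a knot representing a product $x_1x_2$ as above. The links $L$ and $L'$ are homologous modulo 2, so
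$$\Phi_g(L')=b\,\big(\operatorname{tr}\rho_g(x_1x_2)\big)^2\,\Phi_g(L)$$
for a constant $b\ne0$. Thus $\Phi_g(L)$ and $\Phi_g(L')$ cannot both be constant.

**Step 5: torsion.** Suppose that $\mathcal S(M)$ is torsion-free. Localize at the prime ideal $(A^2+1)$. The module remains torsion-free, and each $\Phi_g$ extends to it. All Jones–Wenzl idempotents $f_k$ are defined over the localized ring, because their denominators are products of quantum integers, which specialize to nonzero integers at $A=-i$.

Let $L$ meet $S$ transversely in $k>0$ points. Insert $f_k$ in these strands, and call the resulting skein element $y$. Then $y-L$ is a linear combination of links that can be isotoped to meet $S$ in fewer than $k$ points.

A circle in $S$ surrounding all $k$ strands multiplies $y$ by $-A^{2k+2}-A^{-2k-2}$ [Li, Chapter 14]. This circle also bounds a disk in $S$ that misses the strands. Hence
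$$\big(A^{2k+2}+A^{-2k-2}-A^2-A^{-2}\big)\,y=0,$$
and so $y=0$.

By induction on $k$, the localized module is spanned by links disjoint from $S$. Then $\Phi_g(L)$ is independent of $g$ for every $L$, which contradicts Step 4. ∎

## References

[BD] G. Belletti, R. Detcherry, *On torsion in the Kauffman bracket skein module of 3-manifolds*, arXiv:2406.17454.

[BP] M. Boileau, J. Porti, *Geometrization of 3-orbifolds of cyclic type*, Astérisque 272 (2001).

[BS1] J. Baldwin, S. Sivek, *Instanton L-spaces and splicing*, arXiv:2103.08087.

[BS2] J. Baldwin, S. Sivek, *3-manifold decision problems and Riemann hypotheses*, arXiv:2611.06705.

[Bu] D. Bullock, *Rings of $SL_2(\mathbb C)$-characters and the Kauffman bracket skein module*, Comment. Math. Helv. 72 (1997).

[CHK] D. Cooper, C. Hodgson, S. Kerckhoff, *Three-dimensional orbifolds and cone-manifolds*, MSJ Memoirs 5 (2000).

[CM] C. Cao, G. R. Meyerhoff, *The orientable cusped hyperbolic 3-manifolds of minimum volume*, Invent. Math. 146 (2001).

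[Do] S. Donaldson, *Floer homology groups in Yang–Mills theory*, Cambridge University Press, 2002.

[DS] J. Draisma, R. Shaw, *Singular lines of trilinear forms*, Linear Algebra Appl. 433 (2010).

[Du] W. Dunbar, *Geometric orbifolds*, Rev. Mat. Univ. Complut. Madrid 1 (1988).

[FKL] C. Frohman, J. Kania-Bartoszynska, T. Lê, *Skein algebras of three-manifolds at 4th roots of unity*, arXiv:2212.04558.

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987).

[GSZ1] S. Ghosh, S. Sivek, R. Zentner, *Rational homology 3-spheres and $SL(2,\mathbb C)$ representations*, arXiv:2310.17965.

[GSZ2] S. Ghosh, S. Sivek, R. Zentner, *Homology lens spaces and $SL(2,\mathbb C)$*, arXiv:2509.25019.

[HL] J. Hom, T. Lidman, *Dehn surgery and nonseparating two-spheres*, Open Book Series 5 (2022).

[HP] N. Hoffman, K. Petersen, *Small $PSL(2,\mathbb F)$ representations of Seifert fiber space groups*, arXiv:2209.05478.

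[Ki] R. Kirby (ed.), *Problems in low-dimensional topology*, in Geometric Topology, AMS/IP, 1997.

[Kl] E. Klassen, *Representations of knot groups in $SU(2)$*, Trans. Amer. Math. Soc. 326 (1991).

[KM1] P. Kronheimer, T. Mrowka, *Dehn surgery, the fundamental group and $SU(2)$*, Math. Res. Lett. 11 (2004).

[KM2] P. Kronheimer, T. Mrowka, *Knots, sutures, and excision*, J. Differential Geom. 84 (2010).

[Ku] G. Kuperberg, *Knottedness is in NP, modulo GRH*, Adv. Math. 256 (2014).

[Li] W. B. R. Lickorish, *An introduction to knot theory*, Springer, 1997.

[LPZ] T. Lidman, J. Pinzón-Caicedo, R. Zentner, *Toroidal integer homology three-spheres have irreducible $SU(2)$-representations*, arXiv:2101.02621.

[LS] M. Lackenby, S. Schleimer, *Recognising elliptic manifolds*, arXiv:2205.08802.

[Mo] K. Motegi, *Haken manifolds and representations of their fundamental groups in $SL(2,\mathbb C)$*, Topology Appl. 29 (1988).

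[Mr] M. Mroczkowski, *Kauffman bracket skein module of the connected sum of two projective spaces*, arXiv:1008.1007.

[Pr] J. Przytycki, *Fundamentals of Kauffman bracket skein modules*, Kobe J. Math. 16 (1999).

[Ro] Y. Rong, *Degree one maps between geometric 3-manifolds*, Trans. Amer. Math. Soc. 332 (1992).

[Si] A. Sikora, *Skein modules at the 4th roots of unity*, arXiv:math/0011148.

[Ze] R. Zentner, *Integer homology 3-spheres admit irreducible representations in $SL(2,\mathbb C)$*, Duke Math. J. 167 (2018).
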